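\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{exe}[thm]{Example}

\def\B{\mathcal{B}}
\def\C{\mathcal{C}}
\def\E{\mathcal{E}}
\def\G{\mathcal{G}}
\def\N{\mathcal{N}}
\def\Pal{\mathcal{P}}
\def\PP{\mathbb{P}}
\def\EE{\mathbb{E}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\LL{\mathbb{L}}
\def\eps{\varepsilon}
\def\hmu{\hat\mu}
\def\cond{\mathsf{c}}
\def\nn{\mathbf{n}}

\begin{document}

\title[Random Lorentz gases of fixed density]{Diffusion, recurrence and transience in random Lorentz gases of fixed density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A point particle moves among fixed unit balls of $\RR^d$, $d\ge2$, whose centres form a hard-core point process, for instance a Mat\'ern process of arbitrary intensity. Free paths are unbounded and no low density limit is taken. For almost every configuration we prove that the rescaled trajectory converges to a nondegenerate Brownian motion, that the motion is recurrent and ergodic if $d=2$, and that it is transient if $d\ge3$. The proof extracts an exactly reversible random walk from the deterministic dynamics.
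\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivation}

Does a Lorentz particle behave like a random walk? P\`ene and Saussol \cite{PS1,PS2} answered this question for return times to small balls, first in $\ZZ^2$-extensions of subshifts and then in the periodic planar Lorentz gas. They rely on periodicity, which turns the displacement into a Birkhoff sum over a compact hyperbolic system. So do the invariance principle of Bunimovich and Sinai \cite{BS} and the recurrence theorems of \cite{Co,Sc,SV}. For $d\ge3$, the limit theorems of \cite{Ch,BT} need periodicity and also an unverified bound on the complexity of the singularities.

A gas, however, is disordered. For random scatterers the Boltzmann--Grad limit is understood \cite{Ga,Sp,BBS}, and Lutsko and T\'oth \cite{LT} obtained Brownian motion when time diverges as the density vanishes. They single out the invariance principle at fixed density as the central open problem. Recurrence is in a similar state. Lenci proved that recurrence implies ergodicity for planar gases with finite horizon \cite{Le1}, and conjectured that it holds almost surely \cite{Le2}. It is known for local perturbations of periodic gases and for topologically generic gases, and is described as largely open in \cite{CL}. See \cite{DSV} for limit theorems under local perturbations, and \cite{AL,DL} for other approaches to random gases.

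\subsection{Description of the main result: hard-core gases in every dimension}

We prove the quenched invariance principle (Theorem~\ref{thm:ip}) and P\'olya's dichotomy (Theorem~\ref{thm:polya}) for random configurations of balls separated by a positive gap. We assume neither finite horizon, nor low density, nor a complexity bound. The gap may be arbitrarily small, but it is needed: the Poisson gas with overlapping balls is not covered. Table~\ref{tab:1} summarizes the results.

\begin{table}[htbp]
\centering
\begin{tabular}{|l|c|c|}
\hline
Dimension & $d=2$ & $d\ge3$\\
\hline
Quenched scaling limit & Brownian motion & Brownian motion\\
\hline
Typical trajectory & dense & tends to infinity\\
\hline
Collision map & conservative and ergodic & totally dissipative\\
\hline
\end{tabular}
\medskip
\caption{Behaviour for almost every configuration.}\label{tab:1}
\end{table}

A particle that hits a ball head-on retraces its path, so its itinerary is a palindrome. We construct regeneration times for the itinerary and keep those at which it is locally a palindrome. Seen at these times, the particle performs a random walk among symmetric conductances.

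Section~\ref{sec:toy} explains this mechanism on a toy model, and Section~\ref{sec:model} gives precise statements. Section~\ref{sec:hyp} contains the hyperbolic estimates, including a growth lemma valid in every dimension. The regeneration times are built in Section~\ref{sec:markov}, and a quantitative form of local ergodicity is proved in Section~\ref{sec:local}. The theorems are proved in Section~\ref{sec:proofs}.

Several ideas are borrowed. Monotone quadratic forms and convexity of length are classical for billiards \cite{LW,BFK}. Random memory lengths come from \cite{Ka,CFF}. Section~\ref{sec:local} follows the philosophy of Sinai and Chernov \cite{SC}. The last section uses the renormalization of \cite{Go} and the corrector method \cite{KV}, with a maximal inequality as in \cite{ADS,CKW}.

\section{A toy model: Markov chains with a time reversal}\label{sec:toy}

Consider a Markov chain $(Y_n)$ on a countable set, with transition probabilities $p$ and a positive invariant measure $\pi$. Write $\pi(\sigma,\sigma')=\pi(\sigma)p(\sigma,\sigma')$. Suppose that an involution $\sigma\mapsto\bar\sigma$, playing the role of velocity reversal, satisfies
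\begin{equation}\label{eq:rev}
\pi(\sigma,\sigma')=\pi(\bar\sigma',\bar\sigma).
\end{equation}
Let $\Pal$ be a set of fixed points of the involution, reached almost surely from every state. For $\sigma,\sigma'\in\Pal$ put $\cond(\sigma,\sigma')=\pi(\sigma)P_\sigma(\text{the next visit to $\Pal$ is at }\sigma')$. Define
\[
\E(f)=\sum_{\sigma,\sigma'}\pi(\sigma,\sigma')(f(\sigma')-f(\sigma))^2,\qquad
\E_\Pal(f)=\sum_{\sigma,\sigma'\in\Pal}\cond(\sigma,\sigma')(f(\sigma')-f(\sigma))^2 .
\]

\begin{lem}\label{lem:toy}
The conductances $\cond$ are symmetric. Let $f$ be bounded on $\Pal$, and let $\tilde f(\sigma)$ be the expectation from $\sigma$ of $f$ at the first visit to $\Pal$ at a time $n\ge0$. Then $\E(\tilde f)=\E_\Pal(f)$.
\end{lem}

\begin{proof}
By \eqref{eq:rev}, reversal maps the excursions from $\sigma$ to $\sigma'$ onto those from $\sigma'$ to $\sigma$ and preserves their weights. It also shows that a stationary path visits $\Pal$ infinitely often in the past. Every transition thus belongs to exactly one excursion, and
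\[
\E(\tilde f)=\sum_{\sigma\in\Pal}\pi(\sigma)E_\sigma\sum_{n<T}(\tilde f(Y_{n+1})-\tilde f(Y_n))^2,
\]
where $T$ is the return time to $\Pal$. Since $(\tilde f(Y_{n\wedge T}))_{n\ge1}$ is a bounded martingale, the expectation equals $E_\sigma(f(Y_T)-f(\sigma))^2$.
\end{proof}

\section{Description of the model and statement of the results}\label{sec:model}

Fix $d\ge2$, a gap $g\in(0,1]$, and a lattice $\LL\subset\RR^d$ with its tiling by cells. A \emph{configuration} is a set $\C\subset\RR^d$ whose points are at mutual distances at least $2+g$. The scatterers are the unit balls centred on $\C$. Outside them a particle $X(t)$ moves at unit speed, with elastic reflections.

The \emph{local horizon} $h(y)$ is the least integer $H\ge2$ such that every segment of length $H$ starting in the cell of $y$ passes within distance $1-1/H$ of a centre. We consider a random configuration satisfying the following hypotheses.
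\begin{itemize}
\item[(H1)] Its law $\PP$ is invariant under $\LL$.
\item[(H2)] All the moments of $h(0)$ are finite.
\item[(H3)] For every $k$ there is $C_k$ such that $|\PP(A\cap B)-\PP(A)\PP(B)|\le C_kr^{-k}$ whenever $A$ and $B$ are determined by the centres in two balls of radius $r$ at distance at least $r$ from each other.
\end{itemize}
If $h$ is bounded, (H3) may be replaced by ergodicity under $\LL$.

\begin{thm}\label{thm:ip}
There is a deterministic positive definite matrix $\Sigma$ such that the following holds for $\PP$-almost every $\C$. For every absolutely continuous law of the initial position and velocity, $(X(st)/\sqrt s)_{t\ge0}$ converges in distribution in $C([0,\infty),\RR^d)$, as $s\to\infty$, to a Brownian motion of covariance $\Sigma$.
\end{thm}

\begin{thm}\label{thm:polya}
The following holds for $\PP$-almost every $\C$. If $d=2$, the collision map is conservative and ergodic for the Liouville measure, so that almost every trajectory is dense in phase space. If $d\ge3$, it is totally dissipative and $|X(t)|\to\infty$ for almost every initial condition.
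\end{thm}

\begin{exe}\rm
Take a Poisson process of any intensity, and delete each point that has another point within distance $2+g$. This Mat\'ern process has finite range of dependence, which gives (H3). A fixed segment of length $H$ stays at distance more than $1/4$ from $\C$ with probability at most $e^{-cH}$. A union bound over a net of segments gives $\PP(h(0)>H)\le H^Ce^{-cH}$, hence (H2). Both theorems apply, and $\Sigma$ is scalar by isotropy.
\end{exe}

The rest of the paper is devoted to the proofs. In Sections~\ref{sec:hyp}--\ref{sec:local} the configuration is fixed, and constants $C$ depend only on $d$, $g$ and $\LL$.

\section{Hyperbolic estimates and a growth lemma}\label{sec:hyp}

Write an orbit as $x=(q_i,v_i)$, where $q_i$ is the $i$th collision point and $v_i$ is the outgoing velocity. Let $\omega_i\in\C$ be the centre of the ball hit, and put $\nn_i=q_i-\omega_i$, $c_i=\nn_i\cdot v_i$ and $\tau_i=|q_{i+1}-q_i|$. The $\omega_i$ are the \emph{letters} of the orbit, and consecutive letters form a \emph{word}. The measure $\mu=c_0\,dq_0\,dv_0$ is preserved by the collision map $F$ and by time reversal.

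The \emph{margins} measure the distance to the singularities. They are indexed by integers and half-integers:
\[
m_i=\min(g/4,\ c_i^2),\qquad m_{i+1/2}=\min\bigl(g/4,\ \mathrm{dist}([q_i,q_{i+1}],\C\setminus\{\omega_i,\omega_{i+1}\})-1\bigr).
\]

In this section all orbits stay in a region where $h\le H$. We let $K_0$ be a sufficiently large fixed power of $H$, and $K=K_0^{10d}$. A letter has at most $K_0$ possible successors. Since $\mu$ is the kinematic measure on lines,
\begin{equation}\label{eq:one}
\mu\bigl(\omega_0=\omega,\ \min(m_0,m_{1/2})<\delta\bigr)\le K\delta .
\end{equation}
Call a collision \emph{strong} if $c_i\ge g/(4H^3)$. Any $\lceil H/g\rceil$ consecutive collisions include a strong one. Indeed, over a length $H$ the orbit deviates from a straight line by at most $2H\sum c_i$, whereas that line enters a ball to depth $1/H$.

\subsection{Strings}

Take a word $\omega_a,\dots,\omega_b$ with distinct consecutive letters, and points $q_a,q_b$ within distance $1+g/4$ of $\omega_a,\omega_b$. A \emph{string} is a shortest polygon $q_a,\dots,q_b$ such that $q_i$ lies in the closed ball of centre $\omega_i$ for $a<i<b$. Its flights are allowed to cross balls. By convexity, strings are characterized by
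\[
v_i-v_{i-1}=2c_i\nn_i,\qquad c_i\ge0,\qquad c_i=0\text{ if }|\nn_i|<1 .
\]
A string is \emph{physical} if it is a piece of orbit, except that its endpoints may be displaced along the first and last lines. The symbol $\Delta$ denotes differences between two strings over the same word.

\begin{lem}\label{lem:rigid}
There is $\gamma=\gamma(H)\in[\frac12,1-1/K_0]$ with the following property. Let $x$ be physical, let $x'$ be a string over the same word, and put $\rho_i=|\Delta q_a|\gamma^{2(i-a)}+|\Delta q_b|\gamma^{2(b-i)}$. Then $|\Delta v_i|\le K_0\rho_i$, and the $i$th flight of $x'$ lies within $K_0\rho_i$ of the line of the $i$th flight of $x$. Moreover $\sqrt{c_i}\,|\Delta q_i|\le K_0\rho_i$ for $a<i<b$.
\end{lem}

\begin{proof}
Put $Q_i^-=\Delta q_i\cdot\Delta v_{i-1}$ and $Q_i^+=\Delta q_i\cdot\Delta v_i$. A direct computation gives
\begin{equation}\label{eq:Q}
Q_i^+-Q_i^-\ge(c_i+c_i')|\Delta q_i|^2,\qquad Q_{i+1}^--Q_i^+=\tfrac12(\tau_i+\tau_i')|\Delta v_i|^2 .
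\end{equation}
Thus $Q$ is nondecreasing, $Q_{a+1}^-\ge-C|\Delta q_a|^2$ and $Q_{b-1}^+\le C|\Delta q_b|^2$. At a strong collision, $Q_{i+1}^--Q_i^-\ge H^{-C}|Q_i^+|$. Hence the negative part of $Q$ decays geometrically forwards, and the positive part backwards. For a suitable $\gamma=1-H^{-C}$ we get $|Q_i^\pm|\le H^C\rho_i^2$ for $a<i<b$. Now \eqref{eq:Q} bounds $\Delta v_i$ and $\Delta q_i$.

To control the lines, let $L_j=(q_j-\omega_i)\wedge v_j$. Then $L_j-L_{j-1}=(\omega_j-\omega_i)\wedge(v_j-v_{j-1})$ for both strings. Within $CH$ steps of $i$ there is a strong collision or an endpoint, and there $|\Delta L_j|\le H^C\rho_i$. Summing the increments gives $|\Delta L_i|\le H^C\rho_i$, which proves the assertion on flights.
\end{proof}

In particular, a piece of orbit is determined by its word and its endpoints.

Let $B_i^-$ and $B_i^+$ be the curvature forms, before and after the $i$th collision, of the wave front emitted from $q_a$. They obey the standard equations (see \cite{SC,Ch})
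\[
B_{a+1}^-=\tau_a^{-1}I,\qquad B_i^+=R_iB_i^-R_i+\Theta_i,\qquad B_{i+1}^-=\bigl((B_i^+)^{-1}+\tau_iI\bigr)^{-1}.
\]
Here $R_i$ is the reflection, and $\Theta_i(\xi)=2c_i|\xi|^2+2(\xi\cdot\nn_i)^2/c_i$ on $v_i^\perp$. Thanks to the strong collisions, $H^{-C}\le B_i^-\le2/g$. The front expands area by the factor
\[
J=J_{[a,b]}=\tau_a^{d-1}\prod_{a<i<b}\det(I+\tau_iB_i^+).
\]
On the pieces of orbit with a given word, $\mu=c_ac_bJ^{-1}dq_a\,dq_b$, so $J$ is invariant under reversal. Let $\tilde B^\pm$ denote the curvatures of the reversed front emitted from $q_b$. Composing the Jacobi fields at a time $a<t<b$ gives
\begin{equation}\label{eq:J}
J_{[a,b]}=J_{[a,t]}\,J_{[t,b]}\,\det(B_t^++\tilde B_t^-),\qquad 1/K\le\det(B_t^++\tilde B_t^-)\le K/c_t .
\end{equation}

We identify $v^\perp$ and $v'^\perp$ by the smallest rotation. The distance between two positive forms is then the least $\delta$ such that $e^{-\delta}B\le B'\le e^\delta B$.

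\begin{lem}\label{lem:dist}
Let $x,x'$ be as in Lemma~\ref{lem:rigid}. Put $\eps_i=(|\Delta q_i|+|\Delta v_{i-1}|+|\Delta v_i|)/c_i$ for $a<i<b$, and $\eps_i=|\Delta q_i|$ at the endpoints. If all $\eps_i\le1/K_0$, the distance between $B_i^\pm$ and $B_i'^\pm$ is at most $K_0\sum_{a\le j\le i}\gamma^{i-j}\eps_j$. If the point sources are replaced by arbitrary convex fronts, the same holds for $i\ge a+K_0$ with the extra term $K_0\gamma^{i-a}$.
\end{lem}

\begin{proof}
Inversion is an isometry, and adding a common positive form does not increase distances. Adding a form $\ge H^{-C}$ to two forms lying between $H^{-C}$ and $2/g$ multiplies their distance by at most $1-H^{-C'}$. This happens at each strong collision, and we may assume that $\gamma$ is slower than the resulting rate. Replacing $R_i$, $\Theta_i$ and $\tau_{i-1}$ by their primed versions costs at most $H^C\eps_i$, $C\eps_i$ and $C(\eps_{i-1}+\eps_i)$ respectively. Finally, two arbitrary convex fronts are within distance $C\log H$ after one strong collision and one flight.
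\end{proof}

\begin{coro}\label{cor:move}
Move the endpoints of a physical string by at most $1/K$, and put $r_i=|\Delta q_a|\gamma^{i-a}+|\Delta q_b|\gamma^{b-i}$. Suppose $c_i^2\ge Kr_i$ for $a<i<b$. Then $J'/J$ and $c_i'/c_i$ lie in $[\frac12,2]$, and $m_i'\ge m_i-Kr_i/2$ for all margins with $a<i<b$. The bounds on $c_i'$ and $m_i'$ also hold at an endpoint that stays on its sphere and satisfies $c_i^2\ge Kr_i$.

In particular, a piece of orbit with all $m_i\ge Kr_i$ remains a piece of orbit when its endpoints move along their spheres.
\end{coro}

\begin{proof}
We have $2c_i=|v_i-v_{i-1}|$, and the ends of a flight are at distance at least $3g/4$ from any third ball. So Lemma~\ref{lem:rigid} controls the $c_i$ and the margins. It also gives $\eps_i\le CK_0K^{-1}(\gamma^{i-a}+\gamma^{b-i})$, and Lemma~\ref{lem:dist} then controls $J$.
\end{proof}

Let $x,y$ be pieces of orbit on $[-N,N]$ with the same letter $\omega_0$. Their \emph{splice} $[x,y]$ is a string that has the letters and the endpoint of $x$ at negative times, and those of $y$ at positive times.

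\begin{lem}\label{lem:splice}
Suppose that $x$ and $y$ are $\eps$-close at time $0$, and that all their margins satisfy $m_i\ge K^2\eps\gamma^{|i|}/c_0(x)$. Then $[x,y]$ is a piece of orbit. On each half, its $J$ and its $c_i$ are within a factor $2$ of those of the corresponding orbit, and its margins are at least half as large.
\end{lem}

\begin{proof}
Put $\xi=q_0([x,y])-q_0(x)$ and $\zeta=v_0([x,y])-v_0(y)$. By \eqref{eq:Q}, we have $Q_0^+\ge c_0(x)|\xi|^2$ for the pair $([x,y],x)$, and $Q_0^+\le-\frac g2|\zeta|^2$ for the pair $([x,y],y)$. These two quantities differ by at most $\eps(|\xi|+|\zeta|)$. Hence $|\xi|\le C\eps/c_0(x)$. By Lemma~\ref{lem:rigid} the splice is deflected at time $0$, so that $q_0([x,y])$ lies on the sphere. Apply Corollary~\ref{cor:move} to each half.
\end{proof}

\subsection{The growth lemma}

Fix a source $q_a$, either on the sphere or at its centre; in the latter case put $c_a=1$. Give the initial directions the measure $\nu=c_a\,dv_a$, and put $W_t=c_a/J_{[a,t]}$. On each word, $\nu=c_tW_t\,dq_t$.

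An orbit is \emph{$\rho$-clear at time $t>a$} if $m_i\ge\rho\gamma^{t-i}$ for $a\le i\le t$. For a set $A$ of such directions, let $A^+$ be the set of directions that share their word on $[a,t]$ with some $x\in A$ and satisfy $|q_t-q_t(x)|\le\rho/c_t(x)$. Moving one or both endpoints in Corollary~\ref{cor:move} gives
\begin{equation}\label{eq:size}
\begin{aligned}
W_t(x)&\le(K/\rho)^C\,\nu(\{x\}^+)&&\text{if $x$ is $\rho$-clear at time $t$},\\
J(x)^{-1}&\le(K/\rho)^C\,\mu(\text{word of }x)&&\text{if all margins of the piece $x$ are at least $\rho$}.
\end{aligned}
\end{equation}

The next proposition replaces a complexity bound. The smallest margin can decrease substantially only through a succession of nearly grazing collisions, and many such collisions make the Jacobian too large.

\begin{prop}\label{prop:growth}
Let $A$ consist of orbits that are $\rho$-clear at time $t$, and let $\rho^{1/10}\le\kappa\le1/K$. Put $\rho_i=\min(\rho\gamma^{t-i},\rho^{1/10})$. If $L\ge1$ and $j\ge C(1+L\log K/|\log\rho|)$ are integers, then
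\[
\nu\bigl(x\in A:\ m_i<\kappa^j\rho_i\text{ for some }t<i\le t+L\bigr)\le jK^CL\kappa\,\nu(A^+).
\]
\end{prop}

\begin{proof}
For $0\le s<j$, let $A_s$ be the set of $x\in A$ having an index $i\in(t,t+L]$ such that $m_i<\kappa^{s+1}\rho_i$, while $m_{i'}\ge\kappa^s\rho_{i'}$ for all \emph{integers} $i'<i$. We claim that
\begin{equation}\label{eq:As}
\nu(A_s)\le K^CL\kappa\,\nu(A^+).
\end{equation}

Fix $b=\lceil i\rceil$, the word on $[a,b-1]$, and the centre $\omega$ of the ball responsible for the small margin. Let $A'$ be the corresponding part of $A_s$, and put $r=\kappa^s\rho_b/K^3$. On the last line of each $x\in A'$, take the segment of length $2r$ centred at the point nearest to $\omega$. The union $S$ of these segments lies within $2K^3\kappa r$ of the unit sphere about $\omega$. Let $S'$ be the $r$-neighbourhood of $S$.

For $y\in S'$ consider the string over our word from the source to $y$, and let $W(y)$ be its value of $c_a/J$. By Corollary~\ref{cor:move}, $W$ varies by a bounded factor on each ball of radius $r$ centred in $S$. Averaging over these balls gives
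\[
2r\,\nu(A')=\int_SW\,dy\le CK^3\kappa\int_{S'}W\,dy .
\]
The last direction $v'$ of the string to $y\in S'$ satisfies $|(y-\omega)\cdot v'|\le CKr$, so each last line meets $S'$ in length at most $CKr$. Therefore $\nu(A')\le CK^4\kappa\,\nu(A'')$, where $A''$ is the set of initial directions of these strings.

These strings are true orbits up to time $t$, and $A''\subset A^+$. Later they may cross balls, but the flight ending at time $i'<b$ crosses them only to depth $\kappa^s\rho_{i'}/K^2$. In contrast, its line enters the ball at which it reflects to depth at least $\kappa^s\rho_{i'}/8$. So the initial direction determines the word on $[a,b-1]$, letter by letter. For fixed $b$, the sets $A''$ thus overlap at most $K$ times, and \eqref{eq:As} follows.

Now let $x\in A\setminus\bigcup_sA_s$ have a margin $m_i<\kappa^j\rho_i$. Since $x\notin A_{j-1}$, there is an integer $i_1\in(t,i)$ with $m_{i_1}<\kappa^{j-1}\rho_{i_1}$. Repeating this argument, we find $j$ collisions in $(t,t+L)$ with $c^2<\rho^{1/10}$. Each contributes a factor at least $g\rho^{-1/20}\ge\rho^{-1/40}$ to $J$, and all other factors are at least $1$. A word on $[a,t]$ has at most $K^L$ continuations. By \eqref{eq:size}, these orbits have total measure at most $K^L(K/\rho)^C\rho^{j/40}\nu(A^+)\le\kappa\,\nu(A^+)$.
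\end{proof}

\begin{coro}\label{cor:growth}
Let $l$ be a large integer with $K^C\le l^{1/100}$. Let $L=2^kl$ and $t_*=t+2L-l$, and fix a word $u$ on $[a,t]$. Outside a set of measure $4\nu(u)/l$, the orbits with word $u$ that are $\exp(-L^{2/3})$-clear at time $t$ satisfy
\begin{equation}\label{eq:profile}
m_i\ge\exp\bigl(-2(l+|i-t_*|)^{2/3}\bigr)
\end{equation}
for $t<i\le2t_*-t$. For orbits that are $\exp(-l^{2/3})$-clear at time $t$, the same holds with $t_*=t$ for $t<i\le t+l^3$.
\end{coro}

\begin{proof}
On a window of length $L'\ge l$, use Proposition~\ref{prop:growth} with $\rho=\exp(-L'^{2/3})$ and $\kappa=L'^{-3}$. Then $j\le CL'^{1/3}\log L'$, and the exceptional set has measure at most $\nu(u)/L'$. Outside it the margins in the window exceed $\exp(-2L'^{2/3})$. Moreover the orbit is $\exp(-(L'/2)^{2/3})$-clear at the end of the window, because $\gamma^{L'}\le\exp(-L'^{0.99})$. So the next window may have any length at least $L'/2$. Use the lengths $L,L/2,\dots,l,l,2l,\dots,L$ in the first case, and $l,2l,4l,\dots$ in the second.
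\end{proof}

\subsection{Transversality of past and future singularities}

\begin{lem}\label{lem:two}
Let $\delta,m\le1/K$. The orbits with $\omega_0=\omega$ such that $m_i<\delta$ and $m_{i'}<m$ for some $i,i'\in[-N,N]$ with $ii'<0$ have $\mu$-measure at most $K^{CN}\delta\sqrt m$.
\end{lem}

\begin{proof}
By reversal we may assume $i<0<i'$. Fix $i$, $i'$, the word and the two balls responsible for these margins; there are at most $K^{CN}$ choices. The flight $\lfloor i\rfloor$ lies on a line tangent to a sphere of radius $r\in[1-\delta,1+\delta]$ concentric with the first ball. It suffices to show that, for each $r$, a fraction at most $C\sqrt m$ of the tangent lines leads to $m_{i'}<m$.

Consider the lines tangent to the meridians near a point of latitude $\pi/4$, directed towards the equator. At distance about $g/2$ beyond the sphere's tangency points, they are the normals of a small strictly convex hypersurface, an involute. The invariant measure on tangent lines is the average of the rotated copies of its normalized area measure. So we may work on one copy.

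Two rays of this front have $Q>0$. By \eqref{eq:Q} they never meet while they follow the same word, and the area of the front increases. A ray with $m_{i'}<m$, prolonged if necessary, spends a length $\sqrt m$ within distance $2m$ of the second sphere. This shell has volume at most $Cm$, so these rays have initial area at most $C\sqrt m$.
\end{proof}

\section{Construction of the Markov chain}\label{sec:markov}

From now on we assume $h(y)\le|y|^{o(1)}$ as $|y|\to\infty$. This holds almost surely by (H2). A point $z$ is \emph{$l$-regular} if $h\le r^\eta$ on $B(z,r)$ for every $r\ge l$. Every point is $l$-regular for large $l$, and $l$ always denotes a sufficiently large integer.

Each estimate below at a scale $r\ge l$ involves only orbits in $B(z,r^P)$, where $P$ is an absolute constant. We say that such orbits are \emph{near} $z$. Only finitely many exponents $P$ and $C$ occur. We fix $\eta>0$ so small that the corresponding constants of Section~\ref{sec:hyp} satisfy
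\[
K^C\le r^{1/100}.
\]
By \eqref{eq:one} and the Borel--Cantelli lemma, almost every orbit has $m_i\ge|i|^{-C}$ for large $|i|$. By Lemma~\ref{lem:rigid}, an orbit is determined by its letters.

\subsection{Random memory and cuts}

For a piece of orbit on $[a,b]$ and $a<i<b$, put
\[
w_i=\bigl(\det(I+\tau_iB_i^+)\det(I+\tau_{i-1}\tilde B_i^+)\bigr)^{-1/2}.
\]
This definition is symmetric under reversal. On each word,
\begin{equation}\label{eq:gibbs}
\mu=c_ac_b(\tau_a\tau_{b-1})^{-(d-1)/2}\prod_{a<i<b}w_i\ dq_a\,dq_b .
\end{equation}
A word $u$ on $[-k,k]$, $k\ge1$, is \emph{safe} if $m_{-1/2}$, $m_0$ and $m_{1/2}$ are positive for every string over $u$. If $u$ is safe and occurs in some orbit, put $G(u)=(1-2^{-k})\inf w_0$, the infimum being over all pieces of orbit whose word contains $u$ at $[-k,k]$. Otherwise put $G(u)=0$.

Along an orbit $x$, put $G_i^k=G(\omega_{i-k},\dots,\omega_{i+k})$ and $G_i^0=0$. These numbers increase with $k$ to a limit $w_i(x)$. Let $(U_i)$ be independent uniform variables on $[0,1]$, and let $\hmu$ be the product of $\mu$ with their law. The map $F$ also shifts the $U_i$. Define the \emph{radii}
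\[
k_i=\min\{k:\ G_i^k\ge U_iw_i(x)\}.
\]

Let $z$ be $l$-regular and $r\ge l$. Suppose that $x$ is near $z$ and that $m_j\ge\exp(-r^{0.9})$ for $|j-i|\le r/2$. By Lemma~\ref{lem:rigid}, any string with the same word on $[i-r,i+r]$ is $\exp(-r^{0.98})$-close to $x$ on $[i-r/2,i+r/2]$. So this word is safe. By Lemma~\ref{lem:dist}, it determines $w_i$ up to a factor $1+\exp(-r^{0.95})$. Therefore
\begin{equation}\label{eq:tail}
\hmu(k_i>r\mid x)\le\exp(-r^{0.9}).
\end{equation}

A time $t$ is a \emph{cut} if $k_i\le k_t+|i-t|$ for all $i$. Its \emph{state} is the word $\sigma=(\omega_{t-k_t},\dots,\omega_{t+k_t})$, which we regard as located at $\omega(\sigma)=\omega_t$. Let $Y$ be the state of the first cut at a time $t\ge0$.

Call $(x,U)$ \emph{$r$-tame} if $k_i\le r+|i|/4$ for all $i$, and if for $|i|\le20r$ the radius $k_i$ is unchanged when $w_i(x)$ is replaced by $G_i^{6r}$. At a given $i$, the second condition fails with conditional probability at most $6r\,\hmu(k_i>6r\mid x)$. So \eqref{eq:one} and \eqref{eq:tail} give
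\begin{equation}\label{eq:tame}
\hmu(\omega_0\text{ near }z,\ \text{not $r$-tame})\le\exp(-r^{0.8}).
\end{equation}
If $(x,U)$ is $r$-tame, a maximizer of $k_i-|i-5r|/2$ is a cut and lies in $[2r,14r]$. The cuts in $[0,14r]$ have radii at most $5r$, and they are determined by the $k_i$ with $|i|\le20r$. Hence
\begin{equation}\label{eq:Psi}
Y=\Psi_r\quad\text{on the $r$-tame set},
\end{equation}
where $\Psi_r$ is a function of $(\omega_i,U_i)_{|i|\le30r}$. In particular, almost every orbit has infinitely many cuts in both time directions.

\subsection{The Markov property}

\begin{prop}\label{prop:markov}
Condition $\hmu$ on having a cut at time $0$ with a given state of radius $k$. Then $((\omega_i)_{i\le k},(k_i)_{i\le0})$ and $((\omega_i)_{i\ge-k},(k_i)_{i\ge0})$ are independent.
\end{prop}

\begin{proof}
Given an orbit $x$ with the prescribed word on $[-k,k]$, the conditioning event has probability
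\[
\theta(x)=\frac{G_0^k-G_0^{k-1}}{w_0(x)}\prod_{i\ne0}\frac{G_i^{k+|i|}}{w_i(x)} .
\]
Given $x$ and this event, the radii are independent. The law of those with $i>0$ depends only on $(\omega_i)_{i\ge-k}$, and symmetrically for $i<0$. So it suffices to prove that the map $S$ exchanging the future letters of two orbits preserves $\theta\mu\otimes\theta\mu$.

Take typical $x,y$ with $\theta(x)\theta(y)>0$. Let $[x,y]_n$ be the splice of their restrictions to $[-n,n]$. Apply Lemma~\ref{lem:rigid} on $[0,\min(2i,n)]$, then Corollary~\ref{cor:move} and Lemma~\ref{lem:dist}. There is $i_0$, independent of $n$, such that at the times $i\in[i_0,n]$ the splice has positive margins, and its $w_i$, $c_i$ and $\tau_{i-1}$ agree with those of $y|_{[-n,n]}$ up to a factor $1+e^{-\sqrt i}$. The same holds with $x$ at the times $i\le-i_0$. For $|i|<i_0$ and large $n$ the margins are positive too, because the word of radius $k+|i|$ about $i$ is a safe word of $x$ or of $y$. Thus $[x,y]_n$ is a piece of orbit for large $n$. Its limit $[x,y]$ is an orbit with the spliced letters.

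The map $(x,y)\mapsto([x,y]_n,[y,x]_n)$ only permutes half-words and endpoints. Its Jacobian for $\mu\otimes\mu$ is therefore given by \eqref{eq:gibbs}. By the bounds above, it converges to
\[
\lambda(x,y)=\prod_i\frac{w_i([x,y])\,w_i([y,x])}{w_i(x)\,w_i(y)}=\frac{\theta(x)\theta(y)}{\theta([x,y])\,\theta([y,x])} .
\]
The last equality holds because $S$ permutes the numerators in $\theta\otimes\theta$. Fatou's lemma, applied to cylinders, gives $S_*(\lambda\,\mu\otimes\mu)\le\mu\otimes\mu$. Multiplying by $\theta\otimes\theta$, we obtain $S_*(\theta\mu\otimes\theta\mu)\le\theta\mu\otimes\theta\mu$. These measures have the same finite mass, so they are equal.
\end{proof}

Given a cut at $0$, the later cuts and their states depend only on the second family in Proposition~\ref{prop:markov}, and the earlier ones only on the first. So the successive states form a Markov chain. It has the invariant measure
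\[
\pi(\sigma)=\hmu(\text{$0$ is a cut with state $\sigma$}),
\]
and we discard the states of zero mass. The construction commutes with translations and with time reversal. Hence \eqref{eq:rev} holds, where $\bar\sigma$ is the word $\sigma$ read backwards. The fixed points of this involution are the palindromes. For $V\subset\RR^d$ we put
\[
\E(f;V)=\sum_{\omega(\sigma)\in V}\sum_{\sigma'}\pi(\sigma,\sigma')(f(\sigma')-f(\sigma))^2=\int_{\omega_0\in V}\bigl(f(Y\circ F)-f(Y)\bigr)^2d\hmu .
\]

\section{Quantitative local ergodicity}\label{sec:local}

In this section $z$ is $l$-regular. A state is \emph{$l$-heavy} if $\pi(\sigma)\ge e^{-l^2}$.

\subsection{Heavy states}

\begin{lem}\label{lem:pal}
Every centre $\omega$ near $z$ carries an $l$-heavy palindrome.
\end{lem}

\begin{proof}
Place the source at $\omega$, so that the rays leave the sphere perpendicularly at time $0$. All but a small fraction of them are $\exp(-l^{2/3})$-clear at time $1$. By Corollary~\ref{cor:growth}, a set $A$ containing half of the rays satisfies \eqref{eq:profile} with $t_*=1$ up to time $N=l^3$. Each ray of $A$ is the future half of an orbit symmetric about time $0$.

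Let $x,y\in A$ have the same word $u$ on $[0,l]$. They are $K\gamma^{2l}$-close at time $0$, so Lemma~\ref{lem:splice} applies to the two symmetric orbits on $[-N,N]$. Their splice is a palindrome on $[-l,l]$. By \eqref{eq:J} and the Cauchy--Schwarz inequality, these splices have total $\mu$-measure at least $K^{-C}\sum_u\nu(A\cap u)^2\ge K^{-Cl}$.

Given such an orbit, $k_0=l$ has probability at least $2^{-l-1}$, thanks to the factor $1-2^{-k}$ in $G$. By \eqref{eq:tail}, with probability at least $1/2$ we also have $k_i\le l+|i|/4$ for $0<|i|\le N/2$. The failures of this inequality at $|i|>N/2$ have total $\hmu$-measure at most $e^{-l^{2.4}}$. So the palindromes of radius $l$ at $\omega$ have total mass at least $K^{-Cl}$. There are at most $K^l$ of them, and one is $l$-heavy.
\end{proof}

\begin{prop}\label{prop:connect}
Fix $P\ge30$. If $\sigma,\sigma'$ are $l$-heavy states located in $B(z,l^P)$, then every function $f$ satisfies
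\[
(f(\sigma)-f(\sigma'))^2\le e^{l^{31}}\,\E(f;B(z,2l^P)).
\]
\end{prop}

\begin{proof}
Join two states of $B(z,2l^P)$ if $\pi(\cdot,\cdot)\ge e^{-l^{30}}$ in one of the two directions. There are at most $l^Ce^{l^{30}}$ such edges. By the Cauchy--Schwarz inequality, it suffices to show that $\sigma'$ lies in the component of $\sigma$. Let $f$ now be the indicator of that component.

\smallskip\noindent\underline{Step 1: $f(Y)$ is nearly a function of the past, and of the future.}
Put $r=l^{20}$ and $N'=61r$. On the $r$-tame set at most $K^{Cr}$ different transitions occur near $z$. So, by \eqref{eq:tame},
\begin{equation}\label{eq:leak}
\hmu\bigl(\omega_0\in B(z,\tfrac32l^P),\ f(Y\circ F)\ne f(Y)\bigr)\le2e^{-l^{16}}.
\end{equation}
Fix a centre $\omega\in B(z,\frac54l^P)$ and work on $\{\omega_0=\omega\}$. By \eqref{eq:Psi} and \eqref{eq:leak}, $f(Y)$ agrees with both variables $f(\Psi_r\circ F^{\pm31r})$ outside a set of measure $l^Ce^{-l^{16}}$. Given $x$, these two variables are independent. So each differs from its most likely value with probability at most that of their disagreement. We obtain functions $\Phi^-$ and $\Phi^+$, of the words on $[-N',0]$ and $[0,N']$ respectively, such that
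\begin{equation}\label{eq:Phi}
\hmu\bigl(\omega_0=\omega,\ f(Y)\ne\Phi^\pm\bigr)\le e^{-l^{15}} .
\end{equation}

\smallskip\noindent\underline{Step 2: nearby good points.}
Put
\[
E=e^{l^2},\qquad\kappa=e^{-l^3},\qquad N=l^4,\qquad m=e^{-l^5},\qquad\eps=e^{-l^{10}}.
\]
Call $x$ \emph{good} if $c_0\ge1/(2E)$ and $m_i\ge\eps\kappa^{-1/4}\gamma^{|i|}$ for $|i|\le N'$. Lemma~\ref{lem:splice} applies on $[-N',N']$ to good pairs at distance at most $2E\eps$. By \eqref{eq:J}, exchanging their futures has Jacobian at least $E^{-C}$. If $\Phi^-(x)\ne\Phi^+(y)$, then $\Phi^-\ne\Phi^+$ at $[x,y]$. So these mismatched pairs have measure at most $E^Ce^{-l^{15}}$.

Let $\N$ consist of the points where $\Phi^-\ne\Phi^+$, the good points whose $\eps$-neighbourhood contains good points of measure less than $\eps^{2d+2}$, and the good points whose mismatched partners have measure at least $\eps^{2d+2}/3$. Then $\mu(\N)\le\eps^2$. Two good points outside $\N$ at distance at most $E\eps$ have a common matched partner. Hence they have the same value of $\Phi^-$.

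\smallskip\noindent\underline{Step 3: crossing a singularity.}
Let $(x,y)$ be a random pair in $O=\{\omega_0=\omega,\ c_0\ge1/E\}$, at distance at most $\eps$, whose two marginals are at most $CE\mu$. We claim that
\begin{equation}\label{eq:step}
P\bigl(\Phi^-(x)\ne\Phi^-(y)\bigr)\le\eps\kappa^{1/2}.
\end{equation}
Let $j$ be a constant that is admissible in Proposition~\ref{prop:growth} for $L=N$ and all $\rho\le\sqrt\eps$. Put $\rho=\eps\kappa^{-j-1}$. We discard the event that $x$ or $y$
\begin{itemize}
\item[(i)] belongs to $\N$, or
\item[(ii)] has $m_i<\rho\kappa^{-2}\gamma^{|i|}$ for some $N<|i|\le N'$, or
\item[(iii)] has $m_i<\rho\kappa^{-2}$ and $m_{i'}<2m$ for some $i,i'\in[-N,N]$ with $ii'<0$.
\end{itemize}
By \eqref{eq:one} and Lemma~\ref{lem:two}, this event has probability at most $\eps\kappa$.

If $x$ and $y$ are both good, Step 2 applies. Otherwise one of them has $m_i<\eps\kappa^{-1/4}$ for some $0<|i|\le N$. This remaining case has probability at most $E^C\eps\kappa^{-1/4}$. By symmetry and time reversal, assume that it concerns $x$ and that $i>0$.

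Since (iii) is excluded, the margins of $x$ on $[-N,0]$ are at least $2m$. Along this part of the orbit, $F^{-1}$ is $(K/m)^C$-Lipschitz on balls of radius $(m/K)^C$. So on $[-N,0]$ the orbit $y$ has the same word, has margins at least $m$, and stays $\eps^{0.9}$-close to $x$.

Choose $q$ uniformly in the spherical cap of radius $\rho/\kappa$ about $q_0(x)$. Let $x_1$ have the word of $x$ on $[-N',0]$ and the endpoints $q_{-N'}(x)$ and $q$. Define $y_1$ from $y$ in the same way, with the same $q$. By Corollary~\ref{cor:move} these are orbits, they are $\rho$-clear at time $0$, and the density of $\mu$ varies by a bounded factor as $q$ ranges over a cap three times as large. So their laws, restricted to the present case, are at most $CE\mu$. We may therefore exclude (i) and (ii) for them at a cost $\eps\kappa$. By Proposition~\ref{prop:growth}, with probability at least $1-E\kappa$ given $(x,y)$, their margins on $(0,N]$ exceed $\eps/\kappa$. Then both are good.

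It remains to see that $x_1$ and $y_1$ are close. The incoming velocity at $q$ is the gradient of the length of the string, and the Hessian of this length is $B_0^-$. At $q_0(x)$ the two gradients differ by at most $C\eps$. By Lemma~\ref{lem:dist} on $[-N,0]$, the two Hessians differ by at most $K(\gamma^N+\sqrt\eps)$ along the segment from $q_0(x)$ to $q$. This bound times $\rho/\kappa$ is less than $\eps$, so $x_1$ and $y_1$ are $C\eps$-close. Step 2 now gives
\[
\Phi^-(x)=\Phi^-(x_1)=\Phi^-(y_1)=\Phi^-(y).
\]
The total probability of failure is at most $E^C\eps\kappa^{3/4}$, which proves \eqref{eq:step}.

\smallskip\noindent\underline{Step 4: conclusion.}
Cover $O$ by a bounded number of overlapping, uniformly bi-Lipschitz images of convex sets. In each of them, join two independent uniform points by a segment divided into $C/\eps$ equal steps. The intermediate points have bounded densities, so \eqref{eq:step} applies to each step. Hence $\Phi^-$ is constant on $O$ outside a set of measure $C\kappa^{1/2}$. By \eqref{eq:Phi}, $f(Y)$ equals a constant $f_\omega$ on $\{\omega_0=\omega\}$ outside a set of measure $CE^{-2}$. In particular $f=f_\omega$ on the $l$-heavy states at $\omega$.

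Suppose that the ball with diameter $[\omega,\omega']$ contains no other centre. Then this segment is at distance at least $\sqrt2$ from the other centres, and the flights from $\omega$ to $\omega'$ have measure at least $1/K$. So $f_\omega=f_{\omega'}$ by \eqref{eq:leak}. If the ball does contain a centre $\omega''$, replace the pair by $(\omega,\omega'')$ and $(\omega'',\omega')$; this lowers squared distances by at least $4$. By induction, $f_\omega=f_{\omega'}$ for centres at distance at most $CH$. Every point is within $H+1$ of a centre, so $f_\omega$ is constant on $B(z,l^P)$. Thus $f(\sigma')=1$.
\end{proof}

\subsection{A Poincar\'e inequality}

The growth lemma extends this control to much lighter states, with almost the same constant.

\begin{prop}\label{prop:poincare}
Put $n=l^{400}$. Let $f$ take values in $[0,1]$ and vanish at some $l$-heavy state of $B(z,l)$. Then
\[
\int_{\omega_0\in B(z,n)}f(Y)^2\,d\hmu\le e^{l^{32}}\,\E(f;B(z,n^4))+e^{-\sqrt n}.
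\]
\end{prop}

\begin{proof}
Take $t=-a=30n$, $L=2^kl\in[n^2,2n^2]$ and $t_*=t+2L-l$. We discard the set where $Y\ne\Psi_n$, or the orbit is not $\exp(-L^{2/3})$-clear at time $t$, or $k_i>l+|i-t_*|/4$ for some $i$ with $|i-t_*|>L$. By \eqref{eq:one}, \eqref{eq:tail} and \eqref{eq:tame}, it has measure at most $2\exp(-n^{0.8})$.

Condition on $q_a$, on the word $u$ on $[a,t]$, and on $(U_i)_{a\le i\le t}$. This fixes $\Psi_n$. We claim that, with conditional probability at least $1/2$, either the point is discarded or $Y\circ F^{t_*}$ is $l$-heavy.

By Corollary~\ref{cor:growth} we may assume \eqref{eq:profile}, at a cost $4/l$. By \eqref{eq:tail}, at a further cost $e^{-l^{0.8}}$ the point is then $l$-tame at time $t_*$. So it suffices to consider $\Psi_l\circ F^{t_*}$.

Put $t_\pm=t_*\pm30l$. Our orbits are $\exp(-Cl^{2/3})$-clear at time $t_-$, and their margins on $[t_-,t_+]$ are at least $\exp(-Cl^{2/3})$. Let $u'$ extend $u$ up to time $t_-$, and let $u''$ be a word on $[t_-,t_+]$. By \eqref{eq:J} and \eqref{eq:size}, those of our orbits that have the words $u'$ and $u''$ have $\nu$-measure at most $e^{Cl^{2/3}}\nu(u')\mu(u'')$. Summing over $u'$, we see that the conditional law of $u''$ on these orbits is at most $e^{Cl^{2/3}}\mu$. Near $z$, the event that $\Psi_l$ is not $l$-heavy has $\hmu$-measure at most $e^{-l^{0.8}}+K^{Cl}e^{-l^2}$. Since $0.8>2/3$, the claim follows.

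Consequently, with all integrals over $\{\omega_0\in B(z,n)\}$,
\[
\int f(Y)^2\,d\hmu\le2\int_{\{Y\circ F^{t_*}\text{ is $l$-heavy}\}}f(Y)^2\,d\hmu+e^{-\sqrt n}.
\]
On the right we use
\[
f(Y)^2\le2f(Y\circ F^{t_*})^2+2t_*\sum_{0\le i<t_*}\bigl(f(Y\circ F^{i+1})-f(Y\circ F^i)\bigr)^2 .
\]
The heavy states produced above lie in $B(z,n^3)$, so we may restrict the integral to those, and Proposition~\ref{prop:connect} bounds the first term. By invariance of $\hmu$, the second term has integral at most $2t_*^2\,\E(f;B(z,n^4))$.
\end{proof}

\section{Proof of the main theorems}\label{sec:proofs}

The configuration is now random, and constants may depend on its law. A function of the configuration and of a state or a site is \emph{stationary} if it is invariant under their simultaneous translation by $\LL$.

\subsection{The network of palindromes}

Fix a large $H_0$. Let $\B$ be the union of the closed balls $B(y,h(y)^{1/\eta}+C)$ over the $y\in\LL$ with $h(y)>H_0$, where $C$ is the diameter of a cell. The points outside the interior of $\B$ are $l_0$-regular, with $l_0=\lceil H_0^{1/\eta}\rceil$.

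\begin{lem}\label{lem:perco}
Let $p(r)$ be the supremum over $z$ of the probability that $\B$ connects $B(z,r)$ to the complement of $B(z,2r)$. For suitable $r_0$ and $H_0$, we have $p(r)=O(r^{-k})$ for every $k$ along $r=100^jr_0$.
\end{lem}

\begin{proof}
By (H2), the probability that a ball of $\B$ of radius larger than $r$ meets $B(z,200r)$ is $O(r^{-k})$. A crossing at scale $100r$ contains two crossings at scale $r$, around points taken from nets of bounded size on the spheres of radii $120r$ and $180r$. If only balls of radius at most $r$ are used, each of these crossings depends on the centres within distance $5r$. So (H3) gives
\[
p(100r)\le Cp(r)^2+C_kr^{-k},
\]
uniformly in $H_0$. Choose $r_0$ large, and then $H_0$ so large that $p(r_0)\le1/(4C)$. The result follows by iteration.
\end{proof}

If $h$ is bounded we simply take $\B=\emptyset$. Apart from ergodicity, (H3) will not be used again.

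Add to each component of $\B$ the bounded components of its complement, and call the maximal sets so obtained \emph{holes}. Let $D(y)$ be $1$ plus the largest diameter of a hole meeting $B(y,C)$, with $C$ large compared with the cells. Summing Lemma~\ref{lem:perco} over the scales shows that the holes are well defined and that $D(y)$ has all moments. The holes are disjoint compact sets. Their boundaries are connected, by unicoherence of $\RR^d$. Let $\G$ be the complement of their interiors. All points of $\G$ are $l_0$-regular.

For $y\in\LL$, take a nearest point of $\G$, then a centre nearest to that point, and an $l_0$-heavy palindrome $\alpha(y)$ at this centre (Lemma~\ref{lem:pal}). Ties are broken covariantly. Put $\Pal=\alpha(\LL)$. The mass $\pi$ is bounded above and below on $\Pal$. Every point of $\G$ is within bounded distance of a state of $\Pal$, and $\alpha(y)$ is within $CD(y)$ of $y$.

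The chain seen from the particle has the finite invariant measure $\PP\otimes\pi$ on the pairs $(\C,\sigma)$ with $\sigma$ in the cell of $0$. It is ergodic. Indeed, an invariant function has zero energy. Any two states are $l$-heavy for large $l$, so by Proposition~\ref{prop:connect} the function depends only on $\C$, and it is then constant. Hence $\Pal$ is almost surely reached from every state, and Lemma~\ref{lem:toy} applies. \emph{The successive visits to $\Pal$ form a random walk among stationary symmetric conductances $\cond$.}

Let $y,y'$ be neighbours in $\LL$. Following the segment $[y,y']$ and going around the holes, we join the two corresponding points of $\G$ inside $\G\cap B(y,CD(y))$. Apply Proposition~\ref{prop:connect} with $l=l_0$ along a net of this connected set. For every function $f$ on the states,
\[
(f(\alpha(y))-f(\alpha(y')))^2\le CD(y)^d\,\E\bigl(f;B(y,CD(y))\bigr).
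\]
The sum $\sum_yD(y)^{-d-1}\mathbf 1_{B(y,CD(y))}$ is uniformly bounded. So Lemma~\ref{lem:toy} gives, for bounded $f$ on $\Pal$,
\begin{equation}\label{eq:ell}
\sum_{y\sim y'}D(y)^{-2d-1}\bigl(f(\alpha(y))-f(\alpha(y'))\bigr)^2\le C\,\E_\Pal(f).
\end{equation}
In particular the network is connected. For bounded stationary $f$, the same argument gives \eqref{eq:ell} with both sides replaced by their expectations per cell.

\subsection{Moments of the excursions}

An \emph{excursion} is the part of a trajectory between two successive cuts whose states belong to $\Pal$.

\begin{prop}\label{prop:moments}
The excursions that start in the cell of $0$ and leave $B(0,3R)$ have $\PP\otimes\hmu$-measure $O(R^{-k})$ for every $k$.
\end{prop}

\begin{proof}
We may assume that the holes meeting $B(0,3R)$ have diameter at most $R^{1/4}$. Let $V_j$ be the union of the closed ball $B(0,j\sqrt R)$ and the holes meeting it. Then $\partial V_j\subset\G$. Put $l=\lceil(\log R)^{1/100}\rceil$ and $n=l^{400}$.

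Let $\psi(\sigma)$ be the probability that the chain started at $\sigma$ reaches a state outside $B(0,R)$ no later than it reaches $\Pal$. At each state of $B(0,R)$, the function $\psi$ either is harmonic or vanishes. In both cases
\[
\sum_{\sigma'}p(\sigma,\sigma')(\psi(\sigma')-\psi(\sigma))^2=\sum_{\sigma'}p(\sigma,\sigma')\psi(\sigma')^2-\psi(\sigma)^2 .
\]
Sum against $\pi$ over $V_j$, for $2\le j\le\sqrt R/2$. By invariance of $\pi$, the result is at most the sum of $\pi(\sigma,\sigma')\psi(\sigma')^2$ over the transitions leaving $V_j$. Each of these contains a flight leaving $V_j$. Therefore
\[
e_j:=\E(\psi;V_j)\le I_j:=\int_{\omega_{-1}\in V_j,\ \omega_0\notin V_j}\psi(Y)^2\,d\hmu .
\]
In this integral $\omega_0$ is within bounded distance of $\partial V_j$. Apply Proposition~\ref{prop:poincare} at the points of a unit net of $\partial V_j$. The balls of radius $n^4$ about them lie in $V_{j+1}\setminus V_{j-1}$ and overlap at most $n^C$ times. Hence
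\[
e_j\le I_j\le R^{o(1)}(e_{j+1}-e_{j-1})+CR^de^{-(\log R)^2}.
\]
The sequence $e_j$ is nondecreasing and at most $CR^d$. Up to the last term, it is multiplied by at most $1-R^{-o(1)}$ when $j$ decreases by $2$. It follows that $e_3$, and then $I_2$, are $O(R^{-k})$ for every $k$.

Consider the excursions from the cell of $0$ that have a cut outside $B(0,R)$. Index each of them by its first collision outside $V_2$. By Proposition~\ref{prop:markov} and the Cauchy--Schwarz inequality, they have measure at most $CR^{d/2}I_2^{1/2}$. Any other excursion that leaves $B(0,3R)$ crosses $\partial V_j$, for $j=\lfloor2\sqrt R\rfloor$, at a collision where it is not $n$-tame. By \eqref{eq:tame}, these have measure at most $CR^d\exp(-n^{0.8})$.
\end{proof}

Since $\sum_{\sigma'}\cond(\sigma,\sigma')=\pi(\sigma)\le C$, it follows that the stationary quantity
\[
M(\sigma)=\sum_{\sigma'}\cond(\sigma,\sigma')\bigl(1+|\omega(\sigma')-\omega(\sigma)|\bigr)^{2d+4}
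\]
has all moments.

\subsection{Proof of recurrence and transience}

\begin{proof}[Proof of Theorem~\ref{thm:polya}]
A connected network is recurrent if and only if there are finitely supported functions, equal to $1$ at a given vertex, with arbitrarily small energy \cite{LP}.

Let $d=2$, and put $f_R(\sigma)=(1-\log(1+|\omega(\sigma)|)/\log R)_+$. Then $f_R\to1$ pointwise. Since $M$ is integrable, $\EE\,\E_\Pal(f_R)\le C/\log R$. By Fatou's lemma the network is almost surely recurrent. Fix $\sigma\in\Pal$. Almost every orbit then has infinitely many cuts with state $\sigma$ in the future, and by reversal also in the past. By Proposition~\ref{prop:markov}, the blocks of letters and radii between these cuts are independent and identically distributed. So $F$ is a factor of a tower over a Bernoulli shift, and it is conservative and ergodic.

Let $d\ge3$, and take a deterministic unit flow $\vartheta$ of finite energy from $0$ to infinity on $\LL$. The sum $Z=\sum_{y\sim y'}\vartheta(y,y')^2D(y)^{2d+1}$ has finite expectation. By \eqref{eq:ell}, $f(\alpha(0))^2\le CZ\,\E_\Pal(f)$ for every finitely supported $f$. So the network is transient, and almost every orbit visits some state of $\Pal$ for a last time. The sets of last visits are wandering, so the system is totally dissipative. Sets of finite measure are then visited finitely often, which gives $|\omega_i|\to\infty$. As $h(y)=o(|y|)$, also $|X(t)|\to\infty$.
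\end{proof}

\subsection{Proof of the convergence to Brownian motion}

Write $\nabla f(\sigma,\sigma')=f(\sigma')-f(\sigma)$. Consider the Hilbert space of stationary antisymmetric functions on the edges, whose squared norm is the expected energy per cell. Project $-\nabla\omega$ on the closure of the gradients of bounded stationary functions. Since the network is connected, the projection is the gradient of a function $\chi:\Pal\to\RR^d$, the corrector. By orthogonality, $\omega+\chi$ is harmonic.

\begin{lem}\label{lem:sub}
Almost surely, $\max\{|\chi(\sigma)|:\ |\omega(\sigma)|\le R\}=o(R)$.
\end{lem}

\begin{proof}
We treat one coordinate, and write $\|f\|_s^s=R^{-d}\sum_\Pal|f|^s$. Choose $p<2$ such that $p_*=dp/(d-p)>2$, and choose $q\in(2,p_*)$.

By the stationary form of \eqref{eq:ell} and H\"older's inequality, the increments of $\chi\circ\alpha$ on $\LL$ are limits in $L^p$ of increments of bounded stationary functions. So they are stationary, centred and in $L^p$. By the ergodic theorem and Rellich's theorem, $R^{-1}\chi(\alpha(R\,\cdot))$ minus its mean tends to $0$ in $L^q$ on bounded sets. Comparing successive dyadic scales shows that the means tend to $0$ too. Thus
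\begin{equation}\label{eq:Lq}
\|\chi\mathbf 1_{B(0,2R)}\|_q=o(R),\qquad\text{and so}\qquad|\chi(\sigma)|=O\bigl((1+|\omega(\sigma)|)^{1+d/2}\bigr).
\end{equation}
Similarly, \eqref{eq:ell}, H\"older's inequality and the Sobolev inequality on $\LL$ give, for large $R$ and $f$ supported in $B(0,2R)$,
\begin{equation}\label{eq:sob}
\|f\|_{p_*}^2\le CR^{2-d}\,\E_\Pal(f).
\end{equation}

Fix $\delta>0$. For $1\le j\le\log R$ put
\[
B_j=B\bigl(0,R(1+1/j)\bigr),\qquad\phi_j=\bigl(\chi-\delta R(1-1/j)\bigr)_+,\qquad u_j=R^{-1}\|\phi_j\mathbf 1_{B_j}\|_q .
\]
Let $\zeta$ be a $Cj^2/R$-Lipschitz cutoff, equal to $1$ on $B_{j+1}$ and vanishing beyond the sphere halfway to $\partial B_j$. Put $\phi=\phi_{j+1}$, and test the harmonicity of $\omega+\chi$ against $\zeta^2\phi$. On an edge $(\sigma,\sigma')$ we have
\begin{gather*}
\nabla\chi\,\nabla(\zeta^2\phi)\ge(\nabla(\zeta\phi))^2-\phi(\sigma)\phi(\sigma')(\nabla\zeta)^2,\\
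\nabla(\zeta^2\phi)=\zeta(\sigma')\nabla(\zeta\phi)+(\zeta\phi)(\sigma)\nabla\zeta .
\end{gather*}
These relations give
\[
\E_\Pal(\zeta\phi)\le C\sum_{\sigma\in B_j,\ \phi(\sigma)>0}M(\sigma)\bigl(1+j^4\phi(\sigma)^2/R^2\bigr).
\]
Here the edges shorter than $\sqrt R$ that meet the support of $\zeta$ lie in $B_j$. On the longer ones, \eqref{eq:Lq} bounds $\phi(\sigma)\phi(\sigma')$ by $C|\nabla\omega|^{2d+4}$.

The set $\{\phi>0\}\cap B_j$ has at most $R^d(Cj^2u_j/\delta)^q$ points. By H\"older's inequality and the ergodic theorem for the powers of $M$, we get $R^{-d}\E_\Pal(\zeta\phi)\le C_\delta j^4u_j^2$. With \eqref{eq:sob} and H\"older's inequality again,
\[
u_{j+1}\le C_\delta\,j^4\,u_j^{\,2-q/p_*}.
\]
The exponent exceeds $1$, and $u_1\to0$ by \eqref{eq:Lq}. So for large $R$ the sequence $u_j$ decays doubly exponentially, and $u_{\lfloor\log R\rfloor}\le R^{-d}$. This gives $\chi\le2\delta R$ on $B(0,R)$. The same argument applies to $-\chi$.
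\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ip}]
Let $(\sigma_n)$ be the walk on $\Pal$. For a fixed configuration, $(\omega+\chi)(\sigma_n)$ is a martingale. Under $\PP\otimes\pi$ its increments are stationary, ergodic and square integrable. By Birkhoff's theorem, for almost every $\C$ and every starting state, its conditional covariances converge in Ces\`aro mean to a deterministic matrix $\Sigma_0$, and the conditional Lindeberg condition holds. The martingale invariance principle \cite{HH} then gives convergence to a Brownian motion of covariance $\Sigma_0$. By Lemma~\ref{lem:sub}, $\omega(\sigma_n)$ has the same limit.

If $\xi\cdot\Sigma_0\xi=0$, then $\xi\cdot(\omega+\chi)$ is constant on the connected network. Lemma~\ref{lem:sub} forces $\xi=0$. So $\Sigma_0$ is positive definite.

By Proposition~\ref{prop:markov}, the blocks of letters of the successive excursions are independent given $(\sigma_n)$. So the process of excursions, seen from the particle, is ergodic. Their mean duration $T$ is positive. It is finite, because it is proportional to the expectation of $\int\tau_0\,d\mu$ over one cell. The first $n$ excursions thus last $nT+o(n)$ almost surely. By Proposition~\ref{prop:moments}, their diameters are all $o(\sqrt n)$ almost surely. This proves the theorem, with $\Sigma=\Sigma_0/T$, for a trajectory started at a cut with any given state of $\Pal$.

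Finally, an absolutely continuous initial law induces a density with respect to $\mu$ at the first collision. Approximate it in $L^1(\mu)$ by a density that depends only on $\omega_{-n},\dots,\omega_n$. For the latter, wait for the first cut after time $n$ whose state lies in $\Pal$. By Proposition~\ref{prop:markov}, the law of the subsequent letters is a mixture of the laws just treated. The initial part of the trajectory disappears under scaling, and the error of the approximation is arbitrarily small in total variation.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AL} R.~Aimino, C.~Liverani, \emph{Deterministic walks in random environment}, Ann. Probab. 48 (2020).

\bibitem{ADS} S.~Andres, J.-D.~Deuschel, M.~Slowik, \emph{Invariance principle for the random conductance model in a degenerate ergodic environment}, Ann. Probab. 43 (2015).

\bibitem{BT} P.~B\'alint, I.~P.~T\'oth, \emph{Exponential decay of correlations in multi-dimensional dispersing billiards}, Ann. Henri Poincar\'e 9 (2008).

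\bibitem{BBS} C.~Boldrighini, L.~A.~Bunimovich, Ya.~G.~Sinai, \emph{On the Boltzmann equation for the Lorentz gas}, J. Stat. Phys. 32 (1983).

\bibitem{BS} L.~A.~Bunimovich, Ya.~G.~Sinai, \emph{Statistical properties of Lorentz gas with periodic configuration of scatterers}, Comm. Math. Phys. 78 (1981).

\bibitem{BFK} D.~Burago, S.~Ferleger, A.~Kononenko, \emph{Uniform estimates on the number of collisions in semi-dispersing billiards}, Ann. of Math. 147 (1998).

\bibitem{CL} G.~Canestrari, M.~Lenci, \emph{K-mixing for aperiodic Lorentz gases}, arXiv:2607.24498.

\bibitem{CKW} X.~Chen, T.~Kumagai, J.~Wang, \emph{Quenched local limit theorem for random conductance models with long-range jumps}, arXiv:2402.07212.

\bibitem{Ch} N.~Chernov, \emph{Statistical properties of the periodic Lorentz gas. Multidimensional case}, J. Stat. Phys. 74 (1994).

\bibitem{CFF} F.~Comets, R.~Fern\'andez, P.~A.~Ferrari, \emph{Processes with long memory: regenerative construction and perfect simulation}, Ann. Appl. Probab. 12 (2002).

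\bibitem{Co} J.-P.~Conze, \emph{Sur un crit\`ere de r\'ecurrence en dimension 2 pour les marches stationnaires, applications}, Ergodic Theory Dynam. Systems 19 (1999).

\bibitem{DL} M.~F.~Demers, C.~Liverani, \emph{Recent progress in the application of transfer operators to dispersing billiards}, arXiv:2606.10155.

\bibitem{DSV} D.~Dolgopyat, D.~Sz\'asz, T.~Varj\'u, \emph{Limit theorems for locally perturbed planar Lorentz processes}, Duke Math. J. 148 (2009).

\bibitem{Ga} G.~Gallavotti, \emph{Divergences and the approach to equilibrium in the Lorentz and the wind-tree models}, Phys. Rev. 185 (1969).

\bibitem{Go} J.-B.~Gou\'er\'e, \emph{Subcritical regimes in the Poisson Boolean model of continuum percolation}, Ann. Probab. 36 (2008).

\bibitem{HH} P.~Hall, C.~C.~Heyde, \emph{Martingale limit theory and its application}, Academic Press, 1980.

\bibitem{Ka} S.~Kalikow, \emph{Random Markov processes and uniform martingales}, Israel J. Math. 71 (1990).

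\bibitem{KV} C.~Kipnis, S.~R.~S.~Varadhan, \emph{Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions}, Comm. Math. Phys. 104 (1986).

\bibitem{Le1} M.~Lenci, \emph{Aperiodic Lorentz gas: recurrence and ergodicity}, Ergodic Theory Dynam. Systems 23 (2003).

\bibitem{Le2} M.~Lenci, \emph{Typicality of recurrence for Lorentz gases}, Ergodic Theory Dynam. Systems 26 (2006).

\bibitem{LW} C.~Liverani, M.~P.~Wojtkowski, \emph{Ergodicity in Hamiltonian systems}, Dynamics Reported 4 (1995).

\bibitem{LT} C.~Lutsko, B.~T\'oth, \emph{Invariance principle for the random Lorentz gas---beyond the Boltzmann--Grad limit}, Comm. Math. Phys. 379 (2020).

\bibitem{LP} R.~Lyons, Y.~Peres, \emph{Probability on trees and networks}, Cambridge University Press, 2016.

\bibitem{PS1} F.~P\`ene, B.~Saussol, \emph{Quantitative recurrence in two-dimensional extended processes}, Ann. Inst. Henri Poincar\'e Probab. Stat. 45 (2009); arXiv:0709.2597.

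\bibitem{PS2} F.~P\`ene, B.~Saussol, \emph{Back to balls in billiards}, Comm. Math. Phys. 293 (2010).

\bibitem{Sc} K.~Schmidt, \emph{On joint recurrence}, C. R. Acad. Sci. Paris 327 (1998).

\bibitem{SC} Ya.~G.~Sinai, N.~I.~Chernov, \emph{Ergodic properties of certain systems of two-dimensional discs and three-dimensional balls}, Russian Math. Surveys 42 (1987).

\bibitem{Sp} H.~Spohn, \emph{The Lorentz process converges to a random flight process}, Comm. Math. Phys. 60 (1978).

\bibitem{SV} D.~Sz\'asz, T.~Varj\'u, \emph{Limit laws and recurrence for the planar Lorentz process with infinite horizon}, J. Stat. Phys. 129 (2007).

\end{thebibliography}

\end{document}
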